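\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\step}[1]{\medskip\noindent\underline{$\triangleright$ \emph{#1}}\ }

\begin{document}

\title[Quasi-geostrophic flows under fast rotation]{Dynamics of quasi-geostrophic flows\\ under fast rotation on $\T^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study small smooth solutions of the inviscid quasi-geostrophic (Charney--Hasegawa--Mima) equation on the torus or, equivalently, arbitrary smooth solutions under fast rotation. For almost every deformation radius and every $r$, we prove that the energy spectrum is frozen for times $\eps^{-r}$, where $\eps$ is the size of the datum in a sufficiently high Sobolev space. Meanwhile the vorticity remains of order $\eps$ in $L^\infty$, so that no fluid particle drifts in latitude. The Sobolev norm itself is unstable on these time scales. The proof adapts to a transport equation the low regularity Birkhoff normal form developed by Bernier, Gr\'ebert and Rivi\`ere for Klein--Gordon equations.
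\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The large scale motions of a thin rotating layer of fluid are organized by Rossby waves. In the $\beta$-plane approximation, these are the solutions of
$$
\partial_t(\Delta\psi-F\psi)+\beta\,\partial_x\psi=0,\qquad (x,y)\in\T^2=(\R/2\pi\Z)^2 .
$$
Here $\psi$ is the real valued stream function, $\beta>0$ is the gradient of the Coriolis parameter and $F>0$ is the inverse square of the \emph{deformation radius}. Unless otherwise stated, we take $\beta=1$. The Fourier coefficients of the vorticity $q:=\Delta\psi-F\psi$ solve
$$
\partial_tq_k=i\omega_kq_k\quad\text{where}\quad\omega_k:=\frac{k^x}{|k|^2+F},\quad k=(k^x,k^y)\in\Z^2 .
$$

Each $|q_k|^2$ is thus a constant of the linear motion, but one cannot expect all of them to resist a perturbation. Whatever $F$ is, the zonal modes ($k^x=0$) have frequency zero and $\omega_{(a,b)}=\omega_{(a,-b)}$, so a zonal flow couples these two waves resonantly. Better candidates are the \emph{super-actions}
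$$
J_n(q):=\sum_{|k|^2=n}|q_k|^2,\qquad n\in\N .
$$
The energy carried by the shell $|k|^2=n$ is $J_n/(2n+2F)$, so the sequence $(J_n)$ describes the energy spectrum of the flow.

We ask how long this spectrum is preserved by the quasi-geostrophic equation
\begin{equation}\label{eq:QG}\tag{QG}
\partial_tq+u\cdot\nabla q+\beta\,\partial_x\psi=0,\qquad u=u[q]:=(-\partial_y\psi,\partial_x\psi),\qquad q=\Delta\psi-F\psi .
\end{equation}
This equation was derived by Charney \cite{Cha48} for the atmosphere, and by Hasegawa and Mima \cite{HM78} for drift waves in plasmas. It is a basic model of geostrophic turbulence \cite{Rhi75,CNQ15}. It says that $q+\beta y$ is transported by $u$. Its smooth solutions are global and they conserve the \emph{enstrophy} $\|q\|_{L^2}^2=\sum_nJ_n$.

For a datum of size $\eps\ll1$, the spectrum has no time to move as long as $|t|\ll\eps^{-1}$. On the time scale $\eps^{-1}$, the dynamics is governed by the resonant triads \cite{LG67,Sch94}, and these can move energy from one shell to another. In a bounded domain such triads are scarce, and the physics literature predicts that weak waves then stop cascading \cite{Kar94,CNQ15}. For the damped and randomly forced equation with a typical period, Kuksin and Maiocchi \cite{KM15} proved that the limit given by first order averaging has no cascade. We are not aware of any result for general solutions of \eqref{eq:QG} on $\T^2$ which goes beyond this time scale.

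Our main result reaches all polynomial time scales. For $s\geq0$ and $N\geq1$, we introduce the truncated Sobolev norm
\begin{equation}\label{eq:norm}
\|q\|_{s,N}^2:=\sum_{k\in\Z^2}\lambda(|k|)^2|q_k|^2\quad\text{where}\quad\lambda(\tau):=\langle\min(\tau,N)\rangle^s .
\end{equation}

\begin{theorem}\label{thm:main}
For almost all $F>0$, all $r\geq1$ and all $\nu\in(0,1)$, there exist $s_0\geq3$ and $\delta>0$ with the following property. For all $s\geq s_0$, there exist $\eps_0,C>0$ such that, if $\eps:=\|q(0)\|_{H^s}\leq\eps_0$, then the solution of \eqref{eq:QG} satisfies, for $|t|\leq\eps^{-r}$,
\begin{equation}\label{eq:main1}
\sum_{n\in\N}\big|J_n(q(t))-J_n(q(0))\big|\leq C\eps^{3-\nu},
\end{equation}
\begin{equation}\label{eq:main2}
\|q(t)\|_{L^\infty}\leq C\eps\qquad\text{and}\qquad\|q(t)\|_{s,\eps^{-\delta}}\leq2\eps .
\end{equation}
\end{theorem}

No symmetry or non-degeneracy condition is imposed on the datum. After rescaling, the theorem describes flows of any size under fast rotation.

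\begin{corollary}\label{cor:main}
For almost all $F>0$, all $q^{(0)}\in C^\infty(\T^2;\R)$, all $r\geq1$ and all $\nu\in(0,1)$, there exist $\beta_0,C>0$ such that, for $\beta\geq\beta_0$ and $|t|\leq\beta^r$, the solution of \eqref{eq:QG} with datum $q^{(0)}$ satisfies
$$
\sum_{n\in\N}\big|J_n(q(t))-J_n(q^{(0)})\big|\leq C\beta^{-1+\nu},
$$
and every fluid particle $(x(t),y(t))$ satisfies $|y(t)-y(0)|\leq C/\beta$.
\end{corollary}

Birkhoff normal forms usually reach such time scales by keeping a high Sobolev norm under control. This is impossible here, and the truncation in \eqref{eq:main2} cannot be removed.

\begin{proposition}\label{prop:growth}
Let $F>0$ and let $s\geq3$ be an integer. There exists $C>0$ such that, for all $\eps\in(0,1)$ and $K\geq1$, some smooth solution of \eqref{eq:QG} satisfies
$$
\|q(0)\|_{H^s}\leq C\eps\qquad\text{and}\qquad\|q(K/\eps)\|_{H^s}\geq C^{-1}K^s\eps .
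$$
\end{proposition}

\subsection*{Further bibliographical comments}
On the whole plane and for $F=0$, small localized solutions disperse. This yields long time and even global stability \cite{EW17,PW18}, but no such decay exists on $\T^2$. For the viscous equation on the torus, fast rotation is known to make the flow zonal \cite{AW11}. Quasi-periodic solutions of the forced inviscid equation are constructed in \cite{BFMT25}. The conservation laws alone already restrict the inviscid dynamics \cite{She87}, but they do not fix the spectrum.

Stability for times $\eps^{-r}$ is classical for semilinear Hamiltonian PDEs with non-resonant frequencies \cite{Bam03,BG06}. It is also known for several quasi-linear ones, including water waves in one space dimension \cite{Del12,BD18,BMM24}. All these proofs propagate a bound in $H^s$ with $s$ large.

A different strategy was introduced by Bernier and Gr\'ebert \cite{BG22}, and developed by Bernier, Gr\'ebert and Rivi\`ere \cite{BGR23} for Klein--Gordon equations on $\mathbb S^2$. When the frequencies accumulate polynomially fast on a lattice, the small divisors are controlled by their \emph{smallest} effective index. One can then make the Hamiltonian commute with the low super-actions whatever the high modes do, and a conservation law is all that is needed to bound the latter. This idea is the starting point of the present paper.

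\subsection*{Comments about the results}
$\bullet$ The only assumption on $F$ is the Diophantine condition \eqref{eq:D} below.

\noindent$\bullet$ Any superposition of Rossby waves from a single shell $n$ is an exact solution of \eqref{eq:QG}. On the whole plane, Rossby waves are linearly unstable \cite{Lor72,Gil74}. Here \eqref{eq:main1} shows that the squared $L^2$ distance to this family of solutions, which is $\sum_{n'\neq n}J_{n'}$, varies by $O(\eps^{3-\nu})$ at most.

\noindent$\bullet$ In contrast with \cite{BGR23}, the datum has to be smoother as $r$ increases. However, this smoothness is only needed below the frequency $\eps^{-\delta}$: the estimates only use the bound $\|q(0)\|_{s,\eps^{-\delta}}+\|q(0)\|_{L^\infty}\lesssim\eps$.

\noindent$\bullet$ We do not treat the case $F=0$, in which the frequencies are rational, nor the rotating sphere.

\subsection*{Comments about the proof}
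The Rossby frequencies tend to zero, so the non-resonance argument of \cite{BG22,BGR23} applies to them (Section \ref{sec:F}). The random eigenbasis of \cite{BGR23} is not needed on the torus. On the other hand, three new difficulties appear.

First, the Poisson structure of \eqref{eq:QG} depends on $q$. It becomes constant in the contour variable of Virasoro \cite{Vir81} and Zakharov--Piterbarg \cite{ZP88} (Section \ref{sec:coord}). This variable ceases to exist when the contours overturn, so we only use its Taylor series.

Second, the equation is quasi-linear and the normal form transformations lose derivatives. We never apply them to the solution. We only extract modified energies from them, and an algebraic argument shows that these lose no derivative (Section \ref{sec:ham}).

Third, the enstrophy is far too weak to control the Lipschitz norm of $u$. As in \cite{Bam03,BG06}, we discard the monomials with three high indices. The resulting error contains the \emph{velocity} of the high modes, but not its gradient, and it is therefore negligible as soon as these modes are very small in $L^2$. They do remain very small, because their enstrophy is the conserved total minus the low super-actions. A conservation law traps the high modes in a similar way in \cite{Bam99,BGe23}, and the weight in \eqref{eq:norm} is reminiscent of the $I$-method \cite{CKSTT03}.

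\subsection*{Notations}
The measure on $\T^2$ is normalized, $\|\cdot\|$ is the $L^2$ norm and $\langle\tau\rangle=(1+\tau^2)^{1/2}$. The projectors $\Pi_{\leq N}$ and $\Pi_{>N}$ select the modes $|k|\leq N$ and $|k|>N$. For a tuple $\kk=(k_1,\dots,k_j)\in(\Z^2)^j$, we set $\Sigma\kk=k_1+\dots+k_j$ and $|\kk|=\max_i|k_i|$. We write \eqref{eq:QG} as $\partial_tq=X(q)$, where
$$
X=L+B,\qquad Lq=-\partial_x\psi,\qquad B(q)=-u[q]\cdot\nabla q .
$$
Unless otherwise stated, the constants in $\lesssim$ may depend on $F$, on $s$ and on the degrees of the polynomials involved, but never on $N$ or $\eps$.

\section{A good set of coordinates}\label{sec:coord}

Let $q\in C^\infty(\T^2;\R)$. For $\sigma\in\R$ such that $|\sigma|\,\|\partial_yq\|_{L^\infty}<1$, we define $\Phi^\sigma(q)$ by
$$
\Phi^\sigma(q)\big(x,y+\sigma q(x,y)\big)=q(x,y).
$$
By the method of characteristics, $\Phi^\sigma$ is the flow of the Burgers vector field
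$$
W(q):=-q\,\partial_yq .
$$
Assume that $\|\partial_yq\|_{L^\infty}<1/2$ and set $h=\Phi^1(q)$. Then $q=\Phi^{-1}(h)$, and the level line $\{y+q=\eta\}$ is the graph of $Y(x,\eta):=\eta-h(x,\eta)$. The energy in the old and in the new variable is
$$
H(q):=\frac12\sum_{k}\frac{|q_k|^2}{|k|^2+F},\qquad\mathcal H:=H\circ\Phi^{-1}.
$$
The following fact goes back to \cite{Vir81,ZP88}. Gradients are taken in $L^2$.

\begin{proposition}\label{prop:darboux}
With these notations, $\dd\Phi^1(q)X(q)=\partial_x\nabla\mathcal H(h)$.
\end{proposition}

\begin{proof}
Differentiating $h(x,y+q)=q$ in a direction $\dot q$ gives $\dot h=Y_\eta\,\dot q(x,Y)$. Since $\nabla H=-\psi$, the substitution $y=Y(x,\eta)$ yields
$$
\dd H(q)\dot q=-\int\psi\,\dot q\,\dd x\,\dd y=-\int\psi(x,Y)\,\dot h\,\dd x\,\dd\eta .
$$
Hence $\nabla\mathcal H(h)=-\psi(x,Y)$. Now set $Q=y+q$. The relation $Q(x,Y)=\eta$ gives $Y_\eta=1/Q_y$ and $Y_x=-Q_x/Q_y$. For $\dot q=X(q)=\psi_yQ_x-\psi_xQ_y$, we get
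$$
\dot h=-\psi_yY_x-\psi_x=-\partial_x\big[\psi(x,Y)\big].\qedhere
$$
\end{proof}

\section{A good deformation radius}\label{sec:F}

Let $\mathrm{ht}(p)$ be the largest modulus of the coefficients of a polynomial $p$. We assume that for all $d\geq1$, there exists $a_d>0$ such that
\begin{equation}\label{eq:D}\tag{D}
|p(F)|\geq(1+\mathrm{ht}(p))^{-a_d}\quad\text{for all nonzero integer polynomials $p$ of degree}\leq d .
\end{equation}

\begin{lemma}
Almost every $F>0$ satisfies \eqref{eq:D}.
\end{lemma}

\begin{proof}
Let $p$ be a nonconstant integer polynomial of degree $\leq d$ and of height $\mathfrak h$. If $|p(F)|<\mathfrak h^{-d(d+2)}$, then $F$ is within $\mathfrak h^{-d-2}$ of a root of $p$. There are $O(\mathfrak h^d)$ such polynomials. By the Borel--Cantelli lemma, for almost every $F$ this happens for finitely many $p$ only. As almost every $F$ is transcendental, these exceptions are absorbed by increasing the exponent.
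\end{proof}

Except in Proposition \ref{prop:growth}, $F$ is from now on a fixed number satisfying \eqref{eq:D}. For $\kk\in(\Z^2)^j$, we define the zonal momentum of the shell $n$ and the small divisor by
$$
\mu_n(\kk):=\sum_{i\,:\,|k_i|^2=n}k_i^x,\qquad\Omega(\kk):=\sum_{i=1}^j\omega_{k_i}=\sum_n\frac{\mu_n(\kk)}{n+F}.
$$
We say that $\kk$ is \emph{$N$-resonant} if $\mu_n(\kk)=0$ for all $n\leq N^2$.

\begin{proposition}\label{prop:nr}
For all $j\geq1$, there exists $\alpha>0$ such that, for all $N\geq1$ and all $\kk\in(\Z^2)^j$ which is not $N$-resonant,
$$
|\Omega(\kk)|\geq(1+N)^{-\alpha}.
$$
\end{proposition}

The bound does not depend on the size of the entries of $\kk$, and we do not assume that $\Sigma\kk=0$. The argument is that of \cite[Prop.~2.1]{BG22}.

\begin{proof}
Let $n_1<\dots<n_d$ be the integers $n$ such that $\mu_n(\kk)\neq0$. We have $d\leq j$ and $1\leq n_1\leq N^2$. Set
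$$
S_i:=\sum_{l\leq i}\frac{\mu_{n_l}(\kk)}{n_l+F}=\frac{p_i(F)}{\prod_{l\leq i}(n_l+F)} .
$$
The integer polynomial $p_i$ has degree $<j$ and height $\lesssim n_i^{j}$, and it does not vanish at $-n_1$. By \eqref{eq:D}, there exists $a=a(j,F)$ such that $|S_i|\geq(1+n_i)^{-a}$. Moreover $|\omega_k|\leq|k|^{-1}$, so that $|\Omega(\kk)-S_i|\leq j\,n_{i+1}^{-1/2}$ for $i<d$.

Let $i$ be the first index such that either $i=d$ or $j\,n_{i+1}^{-1/2}\leq\frac12(1+n_i)^{-a}$. Then $|\Omega(\kk)|\geq\frac12(1+n_i)^{-a}$. For $l<i$, we have $n_{l+1}\leq4j^2(1+n_l)^{2a}$. Hence $1+n_i$ is bounded by a power of $1+N$ which depends only on $j$ and $F$.
\end{proof}

\section{Hamiltonian formalism}\label{sec:ham}

\subsection{Functional setting}
By a \emph{polynomial} of degree $j\geq2$ and a \emph{vector field} of degree $i\geq1$, we mean maps defined on $C^\infty(\T^2;\R)$ by
$$
P(q)=\sum_{\kk\in(\Z^2)^j,\ \Sigma\kk=0}P_\kk\,q_{k_1}\cdots q_{k_j},\qquad V(q)_l=\sum_{\kk\in(\Z^2)^i,\ \Sigma\kk=l}V_\kk\,q_{k_1}\cdots q_{k_i}.
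$$
The coefficients are symmetric, they grow at most polynomially, and they are conjugated when $\kk$ is replaced by $-\kk$. We write $P(f_1,\dots,f_j)$ for the associated symmetric multilinear form.

The derivative $V\cdot P:=\dd P(V)$ is a polynomial of degree $n=i+j-1$, with coefficients
\begin{equation}\label{eq:VP}
(V\cdot P)_\kk=j\binom ni^{-1}\sum_{I\subset\{1,\dots,n\},\ \#I=i}P_{\kk_{I^c},\,\Sigma\kk_I}\,V_{\kk_I}.
\end{equation}
The Hamiltonian vector field of $P$ and the Poisson bracket are
$$
V_P:=\partial_x\nabla P,\qquad\{G,P\}:=V_P\cdot G .
$$
This is the Gardner bracket, which is antisymmetric and satisfies the Jacobi identity. For a bounded sequence $\rho:\N\to\R$, we set $J_\rho:=\sum_n\rho(n)J_n$. Since $V_H=L$ and $V_{J_\rho}$ are diagonal,
\begin{equation}\label{eq:diag}
\{P,H\}_\kk=i\,\Omega(\kk)P_\kk,\qquad\{P,J_\rho\}_\kk=2i\Big(\sum_n\rho(n)\mu_n(\kk)\Big)P_\kk .
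\end{equation}

These operations extend to formal series $\sum_{j\geq2}P_j$, where $P_j$ has degree $j$. A vector field $V$ of degree $\geq2$ raises the degree, so that $e^VP:=\sum_a(V\cdot)^aP/a!$ is a well defined formal series. By the Jacobi identity, $e^{V_\chi}$ preserves the bracket when $\chi$ has degree $\geq3$.

\begin{lemma}\label{lem:formal}
The Taylor series of $\mathcal H$ at $0$ is $e^{-W}H$. Denoting it by $\mathcal H$ as well, we have $X\cdot e^WG=e^W\{G,\mathcal H\}$ for every formal series $G$.
\end{lemma}

\begin{proof}
If $P$ has degree $j$, then
$$
P(\Phi^{\pm1}(\sigma q))=\sigma^jP(\Phi^{\pm\sigma}(q))\qquad\text{and}\qquad\partial_\sigma P(\Phi^\sigma(q))=(W\cdot P)(\Phi^\sigma(q)).
$$
So the Taylor series of $P\circ\Phi^{\pm1}$ is $e^{\pm W}P$. Next, if $G$ is a polynomial, Proposition \ref{prop:darboux} gives
$$
X\cdot(G\circ\Phi^1)=\{G,\mathcal H\}\circ\Phi^1
$$
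for small smooth $q$. All the maps involved transform smooth finite dimensional families of small smooth functions into smooth families. Their Taylor series can therefore be composed and differentiated term by term. This proves the identity for polynomials, and hence for formal series.
\end{proof}

\subsection{A class of symbols}
We now describe how the coefficients behave when two indices are much larger than the others. The degree of a rational function $f/g$ on $\R^2$ is $\deg f-\deg g$.

\begin{definition}
Let $M\geq2$ and $A\geq1$. A \emph{symbol of size $(M,A)$} is a rational function
$$
p(\xi)=\ell(\xi)+\frac{f(\xi)}{g(\xi)},
$$
where $\ell,f,g$ are complex polynomials with coefficients bounded by $M^A$, such that $\deg\ell\leq1$, $\deg f<\deg g\leq A$, and the top degree part of $g$ is a power of $|\xi|^2$. The symbol is \emph{flat} if $\ell$ is constant. It is \emph{very flat} if moreover $\deg(f/g)\leq-2$.
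\end{definition}

\begin{lemma}\label{lem:symb}
Let $p,p'$ be symbols of size $(M,A)$. In the following statements, $A'$ depends only on $A$, and the new symbols have size $(M,A')$.
\begin{enumerate}
\item[(a)] The functions $p+p'$ and $p(\pm\xi+\kappa)$, for $\kappa\in\R^2$ with $|\kappa|\leq M^A$, are symbols. These operations preserve flat symbols and very flat symbols.
\item[(b)] If $p$ and $p'$ are flat, then $pp'$ is a flat symbol. If $p$ is very flat, then $pp'$ is a symbol.
\item[(c)] If $p$ is flat and $|\ell|\geq M^{-A}$, then $1/p$ is a flat symbol.
\item[(d)] If $\xi\in\R^2$ and $|\xi|\geq M^{A'}$, then $|p(\xi)-\ell(\xi)|\leq M^{A'}|\xi|^{-1}$.
\item[(e)] If $p(\xi)=p(-\xi-\kappa)$ for some $\kappa\in\R^2$ and all large $\xi\in\Z^2$, then $p$ is very flat.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a) and (b), reduce to a common denominator and count degrees. For (c), write
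$$
\frac1{\ell+f/g}=\frac1\ell-\frac{\ell^{-2}f}{g+f/\ell}.
$$
For (d), note that $|g(\xi)|\geq\frac12|\xi|^{\deg g}$ when $|\xi|\geq M^{A'}$. In (e), the relation holds between rational functions, because the large lattice points are Zariski dense. Thus $p(\,\cdot-\kappa/2)$ is even. A nonzero even rational function has even degree. This shows first that $\ell$ is constant, and then that $f/g$ cannot have degree $-1$.
\end{proof}

Our polynomials and vector fields will depend on $N\geq1$, and sometimes on a sequence $\rho$. We set
$$
M(\kk):=2+N+|\kk| .
$$
We say that a function on $\Z^2$ \emph{is eventually} a symbol of size $(M,A)$ if it coincides with such a symbol for $|\xi|\geq M^A$.

\begin{definition}\label{def:tame}
A family of polynomials $P$ of degree $j\geq2$ is \emph{tame} if there exists $A$, common to the whole family, such that $|P_\kk|\leq M(\kk)^A$ for all $\kk$, and
\begin{enumerate}
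\item[(P)] for all $\kk\in(\Z^2)^{j-2}$, the function $\xi\mapsto P_{\xi,-\xi-\Sigma\kk,\kk}$ is eventually a flat symbol of size $(M(\kk),A)$.
\end{enumerate}
A family of vector fields $V$ of degree $i\geq2$ is \emph{tame} if there exists $A$, common to the whole family, such that $|V_\kk|\leq M(\kk)^A$ for all $\kk$, and
\begin{enumerate}
\item[(V1)] for all $\kk\in(\Z^2)^{i-2}$ and $l\in\Z^2$, the function $\xi\mapsto V_{\xi,l-\xi-\Sigma\kk,\kk}$ is eventually a flat symbol of size $(M(\kk,l),A)$;
\item[(V2)] for all $\kk\in(\Z^2)^{i-1}$, the function $\xi\mapsto V_{\xi,\kk}$ is eventually a symbol of size $(M(\kk),A)$.
\end{enumerate}
\end{definition}

The coefficients of $P$ are symmetric. By Lemma \ref{lem:symb}(e), the symbol in (P) is therefore automatically very flat. This gain is what prevents any loss of derivatives in the next proposition.

We say that $\rho$ is \emph{$N$-admissible} if it is constant on $\{n>N^2\}$.

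\begin{proposition}\label{prop:tame}\leavevmode
\begin{enumerate}
\item[(a)] The energy $H$ and the vector fields $W$ and $B$ are tame. So is the family of the $J_\rho$, where $\rho$ is $N$-admissible and $\sup|\rho|\leq1$.
\item[(b)] If $P$ is tame of degree $\geq3$, then $V_P$ is tame.
\item[(c)] If $V$ and $P$ are tame, then $V\cdot P$ is tame.
\item[(d)] Let $P$ be tame of degree $\geq3$. Set $\chi_\kk=0$ if $\kk$ is $N$-resonant and $\chi_\kk=P_\kk/(i\Omega(\kk))$ otherwise. Then $\chi$ is tame.
\end{enumerate}
\end{proposition}

\begin{proof}
In each case, the polynomial bound on the coefficients is immediate; for (d) it follows from Proposition \ref{prop:nr}. We check the conditions on the symbols. Since $M\geq3$, multiplicative constants are absorbed by increasing $A$.

\step{Proof of (a).}
We have $H_{\xi,-\xi}=\frac12(|\xi|^2+F)^{-1}$, and $(J_\rho)_{\xi,-\xi}=\rho(|\xi|^2)$ is constant for $|\xi|>N$. With $k\wedge k'=k^xk'^y-k^yk'^x$, the two vector fields have coefficients
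$$
W_{k,k'}=-\frac i2(k^y+k'^y),\qquad B_{k,k'}=-\frac{k\wedge k'}2\Big(\frac1{|k|^2+F}-\frac1{|k'|^2+F}\Big).
$$
For $(k,k')=(\xi,l-\xi)$, the first one is constant and the second one has degree $\leq-1$, because $k\wedge k'=\xi\wedge l$. This is (V1). For $k=\xi$ and fixed $k'$, both are affine up to a term of degree $\leq-1$. This is (V2).

\step{Proof of (b).}
If $P$ has degree $j$, then $(V_P)_\kk=ij(\Sigma\kk)^xP_{\kk,-\Sigma\kk}$, where $i$ is the imaginary unit. In (V1), this is a constant times a flat symbol. In (V2), it is an affine function times a very flat symbol, and Lemma \ref{lem:symb}(b) applies.

\step{Proof of (c).}
We evaluate \eqref{eq:VP} at $(k_1,k_2,\kk)$ with $k_1=\xi$ and $k_2=-\xi-\Sigma\kk$. There are three kinds of terms.
\begin{itemize}
\item If $I$ contains neither $1$ nor $2$, the factor $V$ does not depend on $\xi$, and the factor $P$ is eventually flat by (P).
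\item If $I$ contains both $1$ and $2$, the factor $P$ does not depend on $\xi$, and the factor $V$ is eventually flat by (V1).
\item If $I$ contains exactly one of them, the factor $P$ is eventually very flat, and the factor $V$ is eventually a symbol by (V2).
\end{itemize}
All the shifts and all the remaining indices are $O(M(\kk))$. By Lemma \ref{lem:symb}(a)--(b), the sum is eventually a symbol of size $(M(\kk),A')$ for some $A'$. It is symmetric in $k_1$ and $k_2$, so it is flat by Lemma \ref{lem:symb}(e).

\step{Proof of (d).}
When $|\xi|>N+|\Sigma\kk|$, the tuple $(\xi,-\xi-\Sigma\kk,\kk)$ is $N$-resonant if and only if $\kk$ is. If it is, the coefficient of $\chi$ vanishes. If it is not, the divisor
$$
\Omega(\kk)+\omega_\xi+\omega_{-\xi-\Sigma\kk}
$$
is a flat symbol whose constant term is $\Omega(\kk)$. Proposition \ref{prop:nr} bounds this term from below, and we conclude by Lemma \ref{lem:symb}(b)--(c).
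\end{proof}

\subsection{Multilinear estimates}
In its two high frequency arguments, a tame polynomial acts as a multiplication operator plus a smoothing operator. This has the following consequences.

\begin{lemma}\label{lem:multi}
Let $P$ be tame of degree $j$. There exists $A$ such that $|P_\kk|\lesssim N^A$ whenever at most two entries of $\kk$ have modulus $>N$. Moreover, if $f_1,\dots,f_{j-2}$ have their spectra in $\{|k|\leq2N\}$ and $w\in C^\infty(\T^2;\R)$, then
\begin{align}
|P(w,w,f_1,\dots,f_{j-2})|&\lesssim N^A\,\|w\|^2\,\textstyle\prod_i\|f_i\|,\label{eq:multi1}\\
|P(w,B(w),f_1,\dots,f_{j-2})|&\lesssim N^A\,\|u[w]\|_{L^\infty}\|w\|^2\,\textstyle\prod_i\|f_i\|.\label{eq:multi2}
\end{align}
\end{lemma}

\begin{proof}
We let $A$ increase from line to line. Let $\kk\in(\Z^2)^{j-2}$ satisfy $|\kk|\leq2N$, and let $c(\kk)$ be the constant term of the symbol in (P). We use Lemma \ref{lem:symb}(d) when $|\xi|$ exceeds a large power of $M(\kk)$, and the bound on the coefficients otherwise. This gives
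$$
|c(\kk)|+\langle|\xi|\rangle\,\big|P_{\xi,-\xi-\Sigma\kk,\kk}-c(\kk)\big|\lesssim N^A\qquad\text{for all }\xi\in\Z^2,
$$
which contains the first claim. Set
$$
a(z):=\sum_\kk c(\kk)(f_1)_{k_1}\cdots(f_{j-2})_{k_{j-2}}\,e^{i\Sigma\kk\cdot z},\qquad z\in\T^2 .
$$
There are $O(N^{2j})$ tuples $\kk$, and $\langle|\xi+\Sigma\kk|\rangle\lesssim N\langle|\xi|\rangle$. So $\|a\|_{C^1}\lesssim N^A\prod_i\|f_i\|$, and the Cauchy--Schwarz inequality in $\xi$ yields
$$
\Big|P(w,\varphi,f_1,\dots,f_{j-2})-\int a\,w\varphi\Big|\lesssim N^A\|w\|\,\|\varphi\|_{H^{-1}}\prod_i\|f_i\| .
$$
The choice $\varphi=w$ gives \eqref{eq:multi1}. For $\varphi=B(w)=-\operatorname{div}(u[w]w)$, we have
$$
\|\varphi\|_{H^{-1}}\leq\|u[w]\|_{L^\infty}\|w\|\qquad\text{and}\qquad\int a\,w\varphi=\frac12\int(u[w]\cdot\nabla a)\,w^2,
$$
because $u[w]$ is divergence free. This gives \eqref{eq:multi2}.
\end{proof}

\section{Birkhoff normal form}

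We first construct approximate first integrals at the level of polynomials.

\begin{theorem}\label{thm:NF}
Let $m\geq3$. For all $N\geq1$ and all $N$-admissible $\rho$, there exist polynomials $G_j^\rho$ of degree $j$, for $2\leq j\leq m$, such that $G_2^\rho=J_\rho$ and
\begin{equation}\label{eq:NF}
X\cdot(G_2^\rho+\dots+G_m^\rho)=R^\rho\quad\text{where}\quad R^\rho:=B\cdot G_m^\rho .
\end{equation}
Moreover, each $P^\rho\in\{G_2^\rho,\dots,G_m^\rho,R^\rho\}$ has the following properties.
\begin{enumerate}
\item[(a)] It is linear in $\rho$, and $P^\rho_\kk$ only depends on the values $\rho(n)$ with $\sqrt n\leq(m+1)|\kk|$.
\item[(b)] The family of the $P^\rho$, where $N\geq1$ and $\sup|\rho|\leq1$, is tame.
\end{enumerate}
\end{theorem}

\begin{proof}
We call a formal series tame if each of its homogeneous components is tame, and we write $O_j$ for a formal series which starts at degree $j$. By Proposition \ref{prop:tame}, the series $\mathcal H=e^{-W}H=H+O_3$ is tame.

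\step{The normal form.}
We construct tame polynomials $\chi_3,\dots,\chi_m$, where $\chi_j$ has degree $j$, such that $\mathcal T_j:=e^{V_{\chi_j}}\cdots e^{V_{\chi_3}}$ satisfies
$$
\mathcal T_j\mathcal H=H+Z_3+\dots+Z_j+O_{j+1},
$$
and such that the coefficients of $Z_3,\dots,Z_j$ are supported on $N$-resonant tuples.

We start from $\mathcal T_2=\mathrm{id}$, and we assume that $\mathcal T_{j-1}$ has been constructed. By Proposition \ref{prop:tame}(b)--(c), the series $\mathcal T_{j-1}\mathcal H$ is tame. Let $P$ be its component of degree $j$, and let $\chi_j$ be given by Proposition \ref{prop:tame}(d). The operator $e^{V_{\chi_j}}$ does not modify the terms of degree $<j$, and it replaces $P$ by $Z_j:=P+\{H,\chi_j\}$. By \eqref{eq:diag}, we have $(Z_j)_\kk=P_\kk-i\Omega(\kk)(\chi_j)_\kk$, which vanishes unless $\kk$ is $N$-resonant.

\step{The normal form commutes with $J_\rho$.}
Let $\kk$ be $N$-resonant with $\Sigma\kk=0$. Then $\mu_n(\kk)=0$ for $n\leq N^2$, and so
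$$
\sum_{n>N^2}\mu_n(\kk)=(\Sigma\kk)^x=0 .
$$
Since $\rho$ is $N$-admissible, we get $\sum_n\rho(n)\mu_n(\kk)=0$. By \eqref{eq:diag}, $J_\rho$ commutes with each $Z_j$, and also with $H$. Hence $\{J_\rho,\mathcal T_m\mathcal H\}=O_{m+1}$.

\step{Back to the vorticity.}
Let $G_j^\rho$ be the homogeneous components of
$$
G^\rho:=e^W\mathcal T_m^{-1}J_\rho=J_\rho+O_3 .
$$
Since $\mathcal T_m$ preserves the bracket, Lemma \ref{lem:formal} gives
$$
X\cdot G^\rho=e^W\mathcal T_m^{-1}\{J_\rho,\mathcal T_m\mathcal H\}=O_{m+1}.
$$
In other words, $L\cdot G_2^\rho=0$ and $L\cdot G_j^\rho+B\cdot G_{j-1}^\rho=0$ for $3\leq j\leq m$. This proves \eqref{eq:NF}.

Each $P^\rho$ is a finite linear combination of iterated derivatives of $J_\rho$ along the fields $W$, $B$ and $V_{\chi_j}$. These fields are tame and do not depend on $\rho$. This proves (b) and the linearity in $\rho$. Finally, by \eqref{eq:VP}, $P^\rho_\kk$ only involves coefficients $(J_\rho)_{l,-l}$ where $l$ is a sum of some entries of $\kk$. This proves (a).
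\end{proof}

The polynomials $G_j^\rho$ need not be bounded on $L^2$, so we truncate them. We use the notations
$$
v:=\Pi_{\leq N}q,\qquad w:=\Pi_{>N}q,\qquad\phi:=\Pi_{\leq N}B(q)-B(v).
$$
Given a polynomial $P$, we keep only the monomials with at most two indices of modulus $>N$:
$$
P^\flat(q):=P(v)+\dd P(v)[w]+\tfrac12\dd^2P(v)[w,w].
$$
If $P$ is tame, then $P^\flat$ is a continuous polynomial on $L^2$, by Lemma \ref{lem:multi}.

\begin{lemma}\label{lem:phi}
The spectrum of $\phi$ is contained in $\{|k|\leq2N\}$, and
$$
\|\phi\|_{L^\infty}\lesssim N^3\|q\|\,\|\Pi_{>N/2}q\| .
$$
\end{lemma}

\begin{proof}
The first claim is clear. Since $\Pi_{>N}B(\Pi_{\leq N/2}q)=0$, we have
$$
\phi=\Pi_{\leq N}\big(B(q)-B(v)\big)-\Pi_{>N}\big(B(v)-B(\Pi_{\leq N/2}q)\big).
$$
For any $f$ and $g$, we can write $B(f)-B(g)=-\operatorname{div}\big(u[f-g]f+u[g](f-g)\big)$. The $k$-th Fourier coefficient of this function is $\lesssim|k|\,\|f-g\|(\|f\|+\|g\|)$. It remains to sum over $|k|\leq2N$.
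\end{proof}

\begin{proposition}\label{prop:energy}
For all $m\geq3$, there exists $A\geq3$, depending only on $m$ and $F$, such that the following holds. Let $s\geq0$ and $N\geq1$, and let $\rho$ be $N$-admissible with $|\rho(n)|\leq\lambda(\sqrt n)^2$. Set $\mathcal J_\rho:=\sum_{j=2}^m(G_j^\rho)^\flat$. Then, for all $q\in H^3$ with $\|q\|\leq1$,
\begin{align}
|\mathcal J_\rho(q)-J_\rho(q)|&\lesssim N^A\|q\|\,\|q\|_{s,N}^2,\label{eq:en1}\\
|\dd\mathcal J_\rho(q)X(q)|&\lesssim N^A\big(\|q\|^{m-1}+\|\Pi_{>N/2}q\|+\|u[w]\|_{L^\infty}\big)\|q\|_{s,N}^2.\label{eq:en2}
\end{align}
The implicit constants depend only on $m$, $F$ and $s$.
\end{proposition}

\begin{proof}
By density, we may assume that $q$ is smooth. The exponent $A$ increases from line to line, but it never depends on $s$.

\step{Weighted estimates.}
Let $P^\rho$ be one of the polynomials of Theorem \ref{thm:NF}, and let $j$ be its degree. Consider a tuple with $\Sigma\kk=0$, $|k_1|\geq|k_2|\geq\cdots$ and at most two entries of modulus $>N$. Set $\tau=(m+1)|k_1|$.

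If $\tau\geq N$, then $\sup|\rho|\leq\lambda(\tau)^2$. If $\tau<N$, we replace $\rho(n)$ by $0$ for $n>\tau^2$. By Theorem \ref{thm:NF}(a), this does not change $P^\rho_\kk$, and the new sequence is $N$-admissible and bounded by $\lambda(\tau)^2$. In both cases, Theorem \ref{thm:NF}(b) and Lemma \ref{lem:multi} give
$$
|P^\rho_\kk|\lesssim N^A\lambda(\tau)^2\lesssim N^A\lambda(|k_1|)\lambda(|k_2|),
$$
where we used $|k_1|\leq m|k_2|$. We apply the Cauchy--Schwarz inequality in $k_1$, and the bound $\sum_{|k|\leq N}|q_k|\lesssim N\|q\|$ to the indices $k_3,\dots,k_j$. We obtain
\begin{equation}\label{eq:weighted}
|(P^\rho)^\flat(q)|\lesssim N^A\|q\|^{j-2}\|q\|_{s,N}^2 .
\end{equation}
Since $J_\rho^\flat=J_\rho$, this proves \eqref{eq:en1}.

\step{The truncation error.}
Let $P$ be a polynomial. As $L$ is diagonal, $L\cdot P^\flat=(L\cdot P)^\flat$. Differentiating the definition of $P^\flat$, we find
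$$
B\cdot P^\flat(q)=\dd P(v)[B(q)]+\dd^2P(v)[w,B(q)]+\tfrac12\dd^3P(v)[w,w,\Pi_{\leq N}B(q)].
$$
On the other hand, $(B\cdot P)^\flat(q)$ is the part of degree $\leq2$ in $w$ of $\dd P(v+w)[B(v+w)]$, namely
$$
(B\cdot P)^\flat(q)=\dd P(v)[B(q)]+\dd^2P(v)[w,B(q)-B(w)]+\tfrac12\dd^3P(v)[w,w,B(v)].
$$
We subtract these two identities, and we sum over $P=G_j^\rho$. By \eqref{eq:NF}, this gives
$$
\dd\mathcal J_\rho(q)X(q)=(R^\rho)^\flat(q)+\sum_{j=2}^m\Big(\dd^2G_j^\rho(v)[w,B(w)]+\tfrac12\dd^3G_j^\rho(v)[w,w,\phi]\Big).
$$
The first term is estimated by \eqref{eq:weighted} with $j=m+1$. For the others, we use $\sup|\rho|\leq\lambda(N)^2$ together with Lemmas \ref{lem:multi} and \ref{lem:phi}. They are
$$
\lesssim N^A\big(\|u[w]\|_{L^\infty}+\|\Pi_{>N/2}q\|\big)\,\lambda(N)^2\|w\|^2 .
$$
Since $\lambda(N)\|w\|\leq\|q\|_{s,N}$, we get \eqref{eq:en2}.
\end{proof}

\section{Proofs of the main results}

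\subsection{On the global well-posedness of \eqref{eq:QG}}
The operator $q\mapsto u[q]$ is a convolution with a kernel in $L^{4/3}(\T^2)$. Hence
\begin{equation}\label{eq:BS}
\|u[q]\|_{L^\infty}\lesssim\|q\|_{L^4}\leq\|q\|^{1/2}\|q\|_{L^\infty}^{1/2}.
\end{equation}
Since $q+y$ is transported, $\|q(t)\|_{L^\infty}$ grows at most exponentially. The classical theory of the two dimensional Euler equation \cite[Ch.~3]{MB02} therefore applies. Every datum in $H^s$, $s\geq3$, generates a unique solution in $C^0(\R;H^s)\cap C^1(\R;H^{s-1})$. As $\operatorname{div}u=0$ and $L$ is skew-adjoint, $\|q(t)\|$ is constant.

\subsection{Proof of Theorem \ref{thm:main}}
We may assume that $r$ is an integer and that $\eps>0$. We only consider $t\geq0$, since the argument is the same for negative times.

\step{Choice of the parameters.}
Let $m=r+3$ and let $A$ be given by Proposition \ref{prop:energy}. We set
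$$
\delta:=\frac\nu A,\qquad s_0:=\frac{2r+4}\delta,\qquad N:=\eps^{-\delta}.
$$
For $s\geq s_0$, we then have $N^A=\eps^{-\nu}$ and $N^{-s}\leq\eps^{2r+4}$. Moreover $\|q(t)\|\leq\eps$ for all $t$.

\step{The bootstrap assumption.}
Let $T\leq\eps^{-r}$ be the largest time such that
\begin{equation}\label{eq:boot}
\|q(t)\|_{s,N}\leq2\eps\quad\text{and}\quad\|w(t)\|_{L^\infty}\leq1\qquad\text{for }0\leq t\leq T .
\end{equation}
We have $\|q(0)\|_{s,N}\leq\eps$ and $\|w(0)\|_{L^\infty}\lesssim\eps$, so $T>0$ if $\eps_0$ is small. On $[0,T]$, \eqref{eq:boot} and \eqref{eq:BS} give
\begin{equation}\label{eq:tail}
\|\Pi_{>N/2}q\|\lesssim\eps N^{-s}\leq\eps^{2r+5},\qquad\|u[w]\|_{L^\infty}\lesssim\eps^{r+2},\qquad\|v\|_{C^1}\lesssim\|v\|_{H^3}\leq2\eps .
\end{equation}

\step{Control of the super-actions.}
Let $\rho$ be as in Proposition \ref{prop:energy}. By \eqref{eq:en2} and \eqref{eq:tail}, we have $|\partial_t\mathcal J_\rho(q(t))|\lesssim\eps^{r+4-\nu}$ on $[0,T]$. We integrate in time and use \eqref{eq:en1}. This gives
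\begin{equation}\label{eq:Jrho}
|J_\rho(q(t))-J_\rho(q(0))|\lesssim\eps^{3-\nu}\qquad\text{for }0\leq t\leq T,
\end{equation}
uniformly in $\rho$. The choice $\rho(n)=\lambda(\sqrt n)^2$ yields
\begin{equation}\label{eq:imp1}
\|q(t)\|_{s,N}^2\leq\eps^2+C\eps^{3-\nu}.
\end{equation}

\step{Control of the vorticity.}
By the definition of $\phi$, we have $\partial_tv=Lv+B(v)+\phi$. Equivalently,
$$
(\partial_t+u[v]\cdot\nabla)(y+v)=\phi .
$$
Since $y+v+w$ is transported by $u=u[v]+u[w]$, we deduce that
$$
(\partial_t+u\cdot\nabla)w=-\phi-u[w]\cdot\nabla(y+v).
$$
By Lemma \ref{lem:phi} and \eqref{eq:tail}, the right hand side is $O(\eps^{r+2})$ in $L^\infty$. Integrating along the particle paths, we obtain
\begin{equation}\label{eq:imp2}
\|w(t)\|_{L^\infty}\leq\|w(0)\|_{L^\infty}+C\eps^2\lesssim\eps\qquad\text{for }0\leq t\leq T .
\end{equation}

\step{Conclusion.}
If $\eps_0$ is small, \eqref{eq:imp1} and \eqref{eq:imp2} strictly improve \eqref{eq:boot}. By continuity, $T=\eps^{-r}$. Then \eqref{eq:main2} follows from \eqref{eq:boot}, \eqref{eq:tail} and \eqref{eq:imp2}.

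Finally, fix $t\leq T$. Let $\rho(n)$ be the sign of $J_n(q(t))-J_n(q(0))$ for $n\leq N^2$, and let $\rho(n)=0$ otherwise. Then \eqref{eq:Jrho} bounds the part $n\leq N^2$ of the sum in \eqref{eq:main1}. The other part is at most $\|w(t)\|^2+\|w(0)\|^2$, which is $O(\eps^{4r+10})$ by \eqref{eq:tail}. \qed

\subsection{Proof of Corollary \ref{cor:main}}
We may assume that $q^{(0)}\neq0$. The function $\beta^{-1}q(t/\beta)$ solves \eqref{eq:QG} with $\beta=1$. We apply Theorem \ref{thm:main} to it, with $r+2$ instead of $r$ and with $s=s_0$, so that $\eps=\|q^{(0)}\|_{H^s}/\beta$. For large $\beta$, we have $\beta^{r+1}\leq\eps^{-r-2}$. The first estimate is then \eqref{eq:main1} multiplied by $\beta^2$. Moreover, \eqref{eq:main2} gives $\|q(t)\|_{L^\infty}\leq C$ for $|t|\leq\beta^r$. Since $q+\beta y$ is constant along each particle path, we get $\beta|y(t)-y(0)|\leq2C$. \qed

\subsection{Proof of Proposition \ref{prop:growth}}
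We let a zonal flow shear a very short wave. The function $\eps\cos y$ is a steady solution with velocity $(\eps U(y),0)$, where $U(y)=-\sin y/(1+F)$. Given a large integer $n$, we set
$$
\theta:=\eps n^{-s},\qquad f:=\theta\cos\big(n(x-\eps tU(y))\big),\qquad a:=\eps\cos y+f .
$$
Let $q$ be the solution with datum $a(0)$, so that $\|q(0)\|_{H^s}\lesssim\eps$. The difference $e=q-a$ vanishes at $t=0$ and solves
$$
\partial_te+u[q]\cdot\nabla e+u[e]\cdot\nabla(y+a)=-u[f]\cdot\nabla(y+a).
$$
All the frequencies of $f$ have modulus $\geq n$, so $\|u[f]\|\leq\theta/n$. For large $n$, we also have $\|\nabla a\|_{L^\infty}\leq2\eps$ on $[0,K/\eps]$. Since $u[e]\cdot\nabla y=-Le$ is orthogonal to $e$, the $L^2$ energy estimate gives
$$
\|e(K/\eps)\|\leq C_{K,\eps}\,\theta/n .
$$

Now fix a nonzero smooth function $\zeta\geq0$ supported in $\{|y|<1\}$, where $U'\neq0$. Set $g=\zeta(y)\cos(n(x-KU(y)))$. As $n\to\infty$,
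$$
\int q(K/\eps)\,g=\theta\Big(\frac12\int\zeta+o(1)\Big).
$$
On the other hand, $s$ integrations by parts in $y$ show that this integral is $\lesssim(nK)^{-s}\|q(K/\eps)\|_{H^s}$, with a constant which depends only on $s$ and $F$. For large $n$, we conclude that $\|q(K/\eps)\|_{H^s}\gtrsim\theta n^sK^s=\eps K^s$. \qed

\end{document}
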